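# Harder–Narasimhan theory for the deformed Hermitian–Yang–Mills and J-equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the supercritical deformed Hermitian–Yang–Mills (dHYM) equation and the J-equation in unstable classes on compact Kähler manifolds of any dimension. We prove the minimal angle conjecture of Datar–Mete–Song on the supercritical branch: there is a unique dHYM current at the birational minimal angle. It is smooth off an analytic set and is the limit of the dHYM flow. For both equations, the distribution of the moment map along the flow converges to a Harder–Narasimhan measure defined by intersection numbers. We deduce the Atiyah–Bott formula for the J-equation conjectured by Lejmi–Székelyhidi.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n\ge2$, let $\beta=[\omega]$, and let $\alpha\in H^{1,1}(X,\mathbb R)$. Write $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\chi_u=\chi+dd^cu$. In $\omega$-unitary frames we identify real $(1,1)$-forms with Hermitian matrices, with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Put $\theta_j=\operatorname{arccot}\lambda_j\in(0,\pi)$ and $\Theta=\sum\theta_j$. We treat two cases together.

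- **(J)** $\alpha$ is Kähler, $\Gamma=\{A>0\}$, $R(\chi)\omega^n=\chi^n$ and $Q(\chi)\omega^n=-n\chi^{n-1}\wedge\omega$.
- **(H)** $\alpha$ is arbitrary, $\Gamma=\{\Theta<\pi\}$ and $(Q(\chi)+iR(\chi))\omega^n=(\chi+i\omega)^n$.

On $\Gamma$ we have $R>0$, and we set $F=Q/R$. Thus $F=-\operatorname{tr}_\chi\omega$ in (J) and $F=\cot\Theta$ in (H). A smooth form is *admissible* if it lies in $\Gamma$ everywhere. The equation $F=\mathrm{const}$ is the J-equation or the supercritical dHYM equation. Up to a linear function of time,
$$\dot\varphi=F(\chi_\varphi),\qquad\varphi_0=0\tag{1.1}$$
is the J-flow or the dHYM flow of [FYZ].

### Previous results

Smooth solvability is equivalent to numerical stability [SW, CJY, Ch, DP, So, CLT]. On the boundary of the stable region, Murakami [Mu] proved existence and uniqueness of weak solutions and weak convergence of the flows. Partial regularity in semistable classes is proved in [FM, FLZZ].

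For unstable classes, Datar–Mete–Song [DMS] solved both equations on surfaces and made conjectures in higher dimensions. For the J-equation, Fu [Fu] characterized semistability by the minimal slope. Liu [Liu] then constructed the canonical current and proved that the J-flow converges to it, smoothly off an analytic set. He suggested that his ideas might extend to dHYM.

To my knowledge, three problems remained open.

1. The minimal angle conjecture for dHYM [DMS, Conjecture 1.12]. In unstable classes it was known for surfaces, with flow convergence only in symmetric examples.
2. The Harder–Narasimhan picture proposed in [DMS, §1.2]. The limit current does not record the energy that concentrates along its singular set, so it does not directly give the infimum of the moment map energy.
3. The conjecture of Lejmi–Székelyhidi that their lower bound for this infimum [LS, Theorem 2] is sharp. It was known for certain projective bundles [LS, DMS].

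### Results

Consider classes $\gamma=\pi^*\alpha-[E]$, where $\pi:Y\to X$ is a modification from a compact Kähler manifold and $E$ is an effective $\mathbb R$-divisor. We write $\beta$ also for $\pi^*\beta$. Define
$$\text{(J)}\ \ \operatorname{rk}\gamma=\gamma^n,\quad\deg\gamma=-n\gamma^{n-1}\beta;\qquad\text{(H)}\ \ \deg\gamma+i\operatorname{rk}\gamma=(\gamma+i\beta)^n.$$
The slope is $\mu(\gamma)=\deg\gamma/\operatorname{rk}\gamma$.

In case (H), put $p_{s,k}(\gamma)=\operatorname{Re}(\gamma+i\beta)^k-s\operatorname{Im}(\gamma+i\beta)^k$. Call $\gamma$ *$s$-nef* if
$$p_{s,k}(\gamma)\cdot\kappa^{m-k}\cdot W\ge0$$
for all Kähler classes $\kappa$, all irreducible subvarieties $W\subseteq Y$ of dimension $m$, and $1\le k\le m$. Following [DMS], $\gamma$ is *semistable* if $\operatorname{rk}\gamma\ne0$ and $\gamma$ is $\mu(\gamma)$-nef. The *minimal angle* is defined by
$$\cot\theta_{\min}=\sup\{\mu(\gamma):\gamma\text{ semistable}\}.$$

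All currents below are quasi-positive, meaning $T\ge-C\omega$, unless stated otherwise. We write $T_{ac}$ for the absolutely continuous part and $\langle\cdot\rangle$ for the non-pluripolar product.

**Theorem A.** *In case (H), a semistable $\gamma$ exists if and only if $\alpha$ contains a current with $\operatorname{ess\,sup}\Theta(T_{ac})<\pi$. Assume this holds. Then $\theta_{\min}>0$, and:*

*(a) Exactly one current $T\in\alpha$ satisfies $\Theta(T_{ac})\le\theta_{\min}$ a.e.*

*(b) $T$ is smooth outside a proper analytic set $Z$, and $\Theta(T)=\theta_{\min}$ there. It is the unique solution of*
$$\operatorname{Re}\langle(T+i\omega)^n\rangle=\cot\theta_{\min}\operatorname{Im}\langle(T+i\omega)^n\rangle\tag{1.2}$$
*among currents in $\alpha$ with $\Theta(T_{ac})\le\pi$ a.e.*

*(c) For every admissible $\chi\in\alpha$, the flow (1.1) converges to $T$, weakly on $X$ and in $C^\infty_{loc}(X\setminus Z)$.*

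The conjecture in [DMS] omits a branch condition, but one is needed. On $\mathbb P^n$ take $\alpha=\cot(\theta/n)\beta$ with $0<\theta<\pi$, so that $\theta_{\min}=\theta$. Then (1.2) is also solved by $\cot\frac{\theta+\pi}{n}\,\omega+c[H]\in\alpha$, for a hyperplane $H$ and a suitable $c>0$.

Call $\gamma$ a *subobject* of $\alpha$ if it is nef in case (J), or $s$-nef for some $s$ in case (H). Set
$$P_s(\gamma)=\deg\gamma-s\operatorname{rk}\gamma,\qquad V(s)=\max\Big\{0,\ \sup_{\gamma\text{ subobject}}P_s(\gamma)\Big\}.$$
For a vector bundle and its subsheaves, $V$ would be the Legendre transform of the Harder–Narasimhan polygon, and $V''$ would be $\sum r_i\delta_{\mu_i}$. We therefore call $\nu=V''$ the *Harder–Narasimhan measure*. It depends only on $(X,\alpha,\beta)$.

**Theorem B.** *In both cases the following hold.*

*(a) For every $s$,*
$$V(s)=\inf_\chi M_\chi(s),\qquad M_\chi(s):=\int_{\{\chi\in\Gamma\}}(F(\chi)-s)_+\,R(\chi)\,\omega^n,$$
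*where $\chi$ runs over the smooth forms in $\alpha$.*

*(b) Suppose $\alpha$ contains an admissible form. Along any solution $\chi_t=\chi_{\varphi_t}$ of (1.1), the push-forward of $R(\chi_t)\omega^n$ by $F(\chi_t)$ converges weakly to $\nu$. For every convex $\Phi:\mathbb R\to\mathbb R$,*
$$\inf_{\chi\text{ admissible}}\int_X\Phi(F(\chi))R(\chi)\,\omega^n=\int\Phi\,d\nu,$$
*and every flow line is minimizing.*

This is the analogue of the Atiyah–Bott theorem for bundles [AB]. It establishes the numerical part of problem 2; I do not address the Gromov–Hausdorff bubbling also discussed in [DMS].

Let $\mathcal F(\mathcal X)$ and $\|\mathcal X\|$ be the invariant and the norm of a test configuration defined in [LS]. They are recalled in §7.

**Theorem C.** *In case (J), let $\alpha,\beta$ be classes of ample line bundles, and let $\mu=\mu(\alpha)$. Then*
$$\inf_{0<\chi\in\alpha}\|\operatorname{tr}_\chi\omega+\mu\|_{L^2(\chi^n)}=\sup_{\mathcal X}\frac{-\mathcal F(\mathcal X)}{\|\mathcal X\|}=\Big(\int(s-\mu)^2\,d\nu(s)\Big)^{1/2},$$
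*where the quotient is read as $0$ if $\|\mathcal X\|=0$.*

The main new tool is a Morse inequality for subobjects (Theorem 4.2). It gives Theorem B(a), and it produces strict subsolutions with no mass concentration argument. The other new ingredients are an identity showing that limiting energies do not depend on the initial data (§5), and an auxiliary flow that exists in every class (§§2 and 6).

## 2. The operators

For a matrix $A$, write $A+\epsilon$ for $A+\epsilon\,\mathrm{Id}$. A *constraint* is a nonempty closed convex unitarily invariant set of Hermitian matrices that is bounded below and stable under adding semipositive matrices.

Put $P_s=Q-sR$. For $s\in F(\Gamma)$ and $c\ge0$, let
$$K_{s,c}=\{A\in\Gamma:P_s(A)\ge c\},\qquad K_s=K_{s,0}=\{A\in\Gamma:F(A)\ge s\}.$$
In case (H), with $s=\cot\theta$, we have
$$P_s=\frac{\sin(\theta-\Theta)}{\sin\theta\prod\sin\theta_j},\tag{2.1}$$
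and we put $\mathcal C_s=\{A:\sum_{j\ne i}\theta_j\le\theta\text{ for all }i\}\supset K_s$.

**Lemma 2.1.**

*(i) $\Gamma$ is convex, and $F$ and $F-c/R$ are concave and increasing on it. On $K_s$, $R$ has a positive lower bound. The sets $K_{s,c}$ and $\mathcal C_s$ are constraints.*

*(ii) For each $\delta>0$ there is $\epsilon>0$ such that $A+\epsilon\in K_{s,c}$ implies $A\in K_{s-\delta,c}$.*

*(iii) For $\theta\in(0,\pi)$ and $\epsilon>0$ there is $\epsilon'>0$ such that, for any index set $J$, $\sum_J\operatorname{arccot}\lambda_j\le\theta$ implies $\sum_J\operatorname{arccot}(\lambda_j+\epsilon)\le\theta-\epsilon'$.*

*(iv) In (J), $P_s\le0$ on $\partial\Gamma$. In (H), $P_s\le-1$ on $\partial\Gamma\cup(\Gamma\setminus\mathcal C_s)$.*

*Proof.* (i) Convexity can be checked on eigenvalues, and case (J) is standard. In case (H), the polynomial $y^{-1}\operatorname{Im}\prod(\lambda_j+iy)$ is hyperbolic in the direction $(1,\dots,1,0)$, because $\Theta(\lambda+t)$ decreases from $n\pi$ to $0$. The slice $y=1$ of its Gårding cone is $\Gamma$. Hence $\Gamma$ is convex and $\log R$ is concave, so $1/R$ is convex. Also $\partial_iR=\operatorname{Im}\prod_{j\ne i}(\lambda_j+i)>0$, and $R\ge\sin\Theta/\Theta$.

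For positive angles with sum less than $\pi$,
$$\sum\cot\theta_j\,y_j^2\ge\cot\Big(\sum\theta_j\Big)\Big(\sum y_j\Big)^2.\tag{2.2}$$
This follows by induction from the case of two angles $a,b$, where the difference of the two sides is
$$\frac{y_1^2\sin^2b+y_2^2\sin^2a-2y_1y_2\sin a\sin b\cos(a+b)}{\sin a\sin b\sin(a+b)}\ge0.$$
With $y_j=\xi_j/(1+\lambda_j^2)$, the second derivative of $F$ in the direction $\xi$ therefore satisfies
$$-F''=2\csc^2\Theta\Big(\sum\lambda_jy_j^2-\cot\Theta\Big(\sum y_j\Big)^2\Big)\ge0.\tag{2.3}$$
The remaining claims follow, using the result in dimension $n-1$ for $\mathcal C_s$.

(ii) For some $\epsilon_0>0$ we have $K_s-\epsilon_0\subset K_{s-1}$, and $F-c/R$ is bounded below on $K_{s-1}$. Apply concavity on the segment from $A+\epsilon-\epsilon_0$ to $A+\epsilon$.

(iii) Either the sum is at most $\theta/2$, or one of its terms lies in $[\theta/2n,\theta]$. Such a term drops by a definite amount.

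(iv) On $\partial\Gamma$ the claims are immediate. On $\Gamma\setminus\mathcal C_s$ we have $\theta_1<\Theta-\theta<\pi-\theta$. Hence $\sin(\Theta-\theta)\ge\sin\theta_1\sin\theta$, and (2.1) applies. ∎

In case (H) we also use
$$\widehat F_s(A)=\max\{t:A-t\in K_s\},\qquad\text{so that}\quad\Theta(A-\widehat F_s(A))=\operatorname{arccot}s.$$
This function is smooth, concave and elliptic on *all* Hermitian matrices.

Let $G$ denote $F$ or $\widehat F_s$. Write $G_i,G_{ij}$ for its derivatives in the eigenvalues, and $L$ for its linearization. We work where $G$ lies in a fixed compact subinterval of its range. There $\lambda_n\ge1-k_0$ for some $k_0\ge0$. With $\Lambda=\lambda_1+k_0$, we have $0<G_i\le C$ and $C^{-1}\le\Lambda^2G_1\le C$.

**Lemma 2.2.** *There are $N,C$ with the following property. Let $\eta$ be a smooth closed form with $g=G(\eta)$ in the fixed interval. Let $\phi\ge\Lambda$ be smooth, with equality at a point where $\lambda_1\ge N$. At that point, in an eigenframe,*
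$$L\log\phi\ge\frac{g_{1\bar1}}{\Lambda}-C\frac{|g_1|^2}{\Lambda^2}-C.$$

*Proof.* We first show that, for large $\lambda_1$,
$$-\sum G_{ij}\xi_i\bar\xi_j\ge\frac{G_1|\xi_1|^2}{\Lambda}-\frac C\Lambda\Big|\sum G_i\xi_i\Big|^2.\tag{2.4}$$
We may take $\xi$ real. Put $G'=\sum G_i\xi_i$. In case (J) the left side is at least $2\xi_1^2/\lambda_1^3$, which suffices.

For $G=\cot\Theta$, apply (2.2) with $\lambda_1$ replaced by $\lambda_1/4$. This changes the total angle by $O(1/\lambda_1)$, so (2.3) gives
$$-G''\ge\tfrac32G_1\frac{\lambda_1}{1+\lambda_1^2}\xi_1^2-\frac C{\lambda_1}G'^2.$$

For $G=\widehat F_s$, put $\ell_j=\lambda_j-G$, $S=\sum(1+\ell_j^2)^{-1}$ and $y_j=(\xi_j-G')/(1+\ell_j^2)$. Implicit differentiation gives $\sum y_j=0$ and $-G''=\frac2S\sum\ell_jy_j^2$. The same use of (2.2) gives
$$-G''\ge\tfrac32G_1\frac{\ell_1}{1+\ell_1^2}(\xi_1-G')^2.$$
Since $(\xi_1-G')^2\ge\frac34\xi_1^2-3G'^2$, (2.4) holds in all cases.

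Let $r$ be the multiplicity of $\lambda_1$. The perturbation formulas for the top eigenvalue [BCD, Lemma 5] give $\nabla_i\eta_{k\bar l}=\phi_i\delta_{kl}$ for $k,l\le r$. After commuting derivatives using $d\eta=0$, they also give
$$\phi_{i\bar i}\ge\nabla_{\bar1}\nabla_1\eta_{i\bar i}+\sum_{p>r}\frac{|\nabla_i\eta_{p\bar1}|^2}{\lambda_1-\lambda_p}-C\Lambda.$$
Closedness gives $\phi_p=\nabla_1\eta_{p\bar1}$, which vanishes for $1<p\le r$. Put $\xi_i=\nabla_1\eta_{i\bar i}$. Differentiating $g$ twice and dropping nonpositive terms,
$$g_{1\bar1}\le\sum G_i\nabla_{\bar1}\nabla_1\eta_{i\bar i}+\sum G_{ij}\xi_i\bar\xi_j-\sum_{p>r}\frac{G_p-G_1}{\lambda_1-\lambda_p}|\phi_p|^2.$$
Combining the two inequalities,
$$L\phi\ge g_{1\bar1}-\sum G_{ij}\xi_i\bar\xi_j+\sum_{p>r}\frac{G_p|\phi_p|^2}{\lambda_1-\lambda_p}-C\Lambda.$$
Now $\lambda_1-\lambda_p\le\Lambda$, $\xi_1=\phi_1$ and $\sum G_i\xi_i=g_1$. By (2.4),
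$$L\phi\ge g_{1\bar1}+\Lambda^{-1}\sum G_i|\phi_i|^2-C\Lambda^{-1}|g_1|^2-C\Lambda,$$
which is the claim. ∎

Once the potential and $\Lambda$ are locally bounded, the Evans–Krylov theory for complex equations [TWWY, Chu] and Schauder theory give local bounds on all derivatives. This applies to both the elliptic and the parabolic equations below.

**Lemma 2.3.** *If $\chi$ takes values in the domain of $G$, the flow $\dot\varphi=G(\chi_\varphi)$, $\varphi_0=0$, exists for all time, and $g=\dot\varphi$ stays within its initial range. There are $B_0,C_0$ such that $U=\log\Lambda+B_0g^2$ has the following property. Suppose $\Psi$ is smooth and $U+\Psi$ attains at $(x,t)$, $t>0$, its maximum over nearby points and earlier times. If $\lambda_1(x,t)\ge N$, then $(\partial_t-L)\Psi\ge-C_0$ there.*

*Proof.* The bound on $g$ follows from $\dot g=Lg$. Define $\phi$ by $\log\phi+B_0g^2+\Psi=(U+\Psi)(x,t)$. Then $\phi\ge\Lambda\ge\eta_{1\bar1}+k_0$ for $\eta=\chi_\varphi$, with equality at $(x,t)$. So $\dot\phi\le g_{1\bar1}$ there, and Lemma 2.2 gives
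$$(\partial_t-L)\log\phi\le C+C|g_1|^2/\Lambda^2.$$
Since $(\partial_t-L)g^2\le-2G_1|g_1|^2$, the property holds for large $B_0$. Taking $\Psi=-(C_0+1)t$ bounds $\Lambda$ on finite time intervals, which gives long-time existence. ∎

## 3. Currents satisfying a constraint

Let $K$ be a constraint. For a quasi-positive current $T$, closed or not, write $T\in K$ if $T_{ac}\in K$ a.e. For a smooth strictly positive $(n-1,n-1)$-form $\Omega$, let $h_K(\Omega)=\min_{A\in K}A\wedge\Omega$, a continuous top-degree form. By Lebesgue decomposition and separation,
$$T\in K\iff T\wedge\Omega\ge h_K(\Omega)\text{ as measures, for all such }\Omega.\tag{3.1}$$
So the condition is convex and weakly closed.

For each $\epsilon>0$ there is $N$ such that
$$\lambda\in K\ \Longrightarrow\ \min(\lambda,N)+\epsilon\in K.\tag{3.2}$$
Otherwise take counterexamples $\lambda^N$ converging in $(-\infty,\infty]^n$. For a fixed large $N_0$ and all large $N$ we have $\min(\lambda^N,N)+\epsilon\ge\lambda^{N_0}$, a contradiction.

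By (3.2), replacing $\omega$ with a sufficiently close constant-coefficient form changes the constraint by at most $2\epsilon$. In particular:

**(V)** *If $\chi_u\in K$ and a smooth $q$ touches $u$ from above at $x$, then $\chi_q(x)\in K$.*

Indeed, mollifications of a local potential decrease to it and satisfy the constant-coefficient constraint up to $2\epsilon$. After the contact is made strict, their contact points with the test function converge to $x$; compare [Mu].

The next proposition follows the duality method of Lamari [La]. A version for the J-equation is in [Liu].

**Proposition 3.1.** *Either $\alpha$ contains a current in $K$, or it contains a smooth form that lies in $K$ at no point.*

*Proof.* Let $\mathscr S$ be the set of all currents in $K$, closed or not. Let $\mathscr A$ be the affine space of all closed distributional forms in $\alpha$. The functional $S\mapsto\int S\wedge\omega^{n-1}$ has weakly compact sublevel sets on $\mathscr S$ and is constant on $\mathscr A$. So $\mathscr S-\mathscr A$ is convex and weakly closed.

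If it misses $0$, Hahn–Banach gives a smooth $\Omega$ with $\int(S-T)\wedge\Omega\ge1$ for all $S\in\mathscr S$, $T\in\mathscr A$. This forces $dd^c\Omega=0$ and $\Omega\ge0$. After adding a small multiple of $\omega^{n-1}$, we have $\Omega>0$ and the lower bound is still positive. Taking for $S$ a measurable pointwise minimizer gives $\int\chi\wedge\Omega<\int h_K(\Omega)$ for $\chi\in\alpha$.

Choose a smooth top-degree form $\Upsilon<h_K(\Omega)$ with $\int\Upsilon=\int\chi\wedge\Omega$. The elliptic operator $u\mapsto dd^cu\wedge\Omega$ has index zero and kernel $\mathbb R$, so its image consists of all forms of integral zero. A solution of $\chi_u\wedge\Omega=\Upsilon$ is nowhere in $K$. ∎

We say $u$ has *analytic singularities* if there are a coherent ideal $\mathfrak a$, an integer $m\ge1$ and a log resolution $\pi:Y\to X$ with $\mathfrak a\mathcal O_Y=\mathcal O(-mE)$, such that $\pi^*\chi_u=[E]+\eta$ with $\eta$ smooth. The *residual class* $\gamma=[\eta]$ satisfies $P_s(\gamma)=\int P_s((\chi_u)_{ac})\,\omega^n$.

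The following refinement of Demailly's theorem [D1] is due to Liu [Liu] for the J-equation and to Fu–Li–Zhang–Zhang [FLZZ, §2.2] for general constraints. We include their argument, with the minor addition of the function $f$.

**Proposition 3.2.** *Let $f$ be continuous and $\chi_u-f\omega\in K$. For each $\epsilon>0$ there is $u'\ge u-C$ with analytic singularities such that $\chi_{u'}-(f-\epsilon)\omega\in K$.*

*Proof. Local step.* Let $dd^cv$ satisfy a Euclidean constraint $K'$ near a closed ball. Let $\mathcal B$ be the diagonal Bergman kernel of the ball for the weight $\phi=m(v+a|z|^2)$, and put $H=m^{-1}dd^c\log\mathcal B$. We claim that $H-a+2\epsilon\in K'$ for $a\ge a(K',\epsilon)$. By decreasing mollification we may assume $v$ is smooth.

Let $e$ be the normalized reproducing kernel at $x$, and let $\ell$ be a complex affine function vanishing at $x$. The extremal description of the Bergman metric gives $|d\ell|^2_{(mH)^{-1}}\le\|\ell e\|^2=\|\bar\ell e\|^2$ at $x$. The function $\bar\ell e$ is orthogonal to holomorphic functions, so Hörmander's estimate applies to it. With $A=dd^cv$, and $\mathbb E$ the average for the probability measure $|e|^2e^{-\phi}$, we obtain
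$$H(x)^{-1}\le D:=\mathbb E\,(A+a)^{-1}.$$
Therefore
$$H(x)-a\ge D^{-1}-a\ge a-a^2D=\mathbb E\big[aA(A+a)^{-1}\big].$$
For large $a$ we have $a\lambda/(a+\lambda)\ge\min(\lambda,N)-\epsilon$ for all relevant eigenvalues. The claim follows from (3.2) and convexity.

*Gluing.* Fix $a$ large enough for all translates of $K$ by constants in a bounded interval. Choose small coordinate balls $B_j''\Subset B_j'\Subset B_j$, with the $B_j''$ covering $X$. We require that $\operatorname{osc}f$ and $a|\omega-dd^c|z|^2|$ are sufficiently small on $B_j$. Write $\chi+a\omega=dd^cq_j$, let $\mathcal B_j$ be the kernel on $B_j$ for $\phi_j=m(u+q_j)$, and put $u_j=m^{-1}\log\mathcal B_j-q_j$. The local step gives $\chi_{u_j}-(f-C\epsilon)\omega\in K$. The Ohsawa–Takegoshi theorem gives $u_j\ge u-C$.

Near $x\in B_j'\cap B_k'$ write $\phi_j-\phi_k=2\operatorname{Re}h$ with $h$ holomorphic. Multiply an extremal function at $x$ by $e^{-h}$ and cut it off. Then solve $\bar\partial$ on $B_k$ with weight $\phi_k+|z|^2+n\log|z-x|^2$. This gives $|u_j-u_k|\le C_1/m$ on $B'_j\cap B'_k$, with $C_1$ independent of $m$.

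Let $\rho_j$ be cutoffs supported in $B_j'$ and equal to $1$ on $B_j''$. Let $u'$ be the regularized maximum, of width $1/m$, of the functions $u_j+(C_1+3)\rho_j/m$ on $B_j'$. By convexity it satisfies the required constraint up to $C\epsilon$ when $m$ is large. It has analytic singularities because orthonormal bases generate the multiplier ideal of $mu$ [D1]. ∎

**Lemma 3.3.** *Let $\gamma=\pi^*\alpha-[E]$.*

*(i) If $\gamma$ contains a smooth form lying in $K_s$ on a dense open set, then $\gamma$ is a subobject of positive rank. In case (H), if $P_s(\gamma)\ge0$ and $\gamma$ contains a smooth form lying in $\mathcal C_s$ on a dense open set, then $\gamma$ is $s$-nef.*

*(ii) Let $\gamma$ be a subobject, $\kappa$ a Kähler form on $Y$, and $\epsilon>0$. For small $\delta>0$, the class $\gamma+\epsilon[\kappa]$ contains a form that is admissible with respect to $\pi^*\omega+\delta\kappa$. In particular $\operatorname{rk}\gamma\ge0$.*

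*Proof.* Case (J) is clear. In case (H), let $\eta\in\mathcal C_s$ and $k<n$. In an eigenframe $p_{s,k}(\eta)$ is diagonal. Its coefficients are given by (2.1) for $k$ of the angles, so they are nonnegative. By continuity $p_{s,k}(\eta)\ge0$ on $Y$, which proves (i).

For (ii) we use G. Chen's theorem [Ch, Proposition 5.2] in the following form. Let $\omega'$ be a Kähler form on $Y$ and define $p'_{s,m}$ using $[\omega']$. Suppose that for some $\epsilon'>0$,
$$p'_{s,m}(\gamma'+t[\kappa])\cdot W\ge\epsilon'\int_W\omega'^m$$
for all $t\ge0$ and all $m$-dimensional $W\subseteq Y$. Then $\gamma'$ contains a smooth form with $\Theta<\pi$.

Take $\omega'=\pi^*\omega+\delta\kappa$ and $\gamma'=\gamma+\epsilon[\kappa]$, with $\gamma$ $s$-nef. The binomial formula gives
$$p'_{s,k}(\gamma')\cdot[\kappa]^{m-k}\cdot W\ge(\epsilon^k-C\delta)\int_W\kappa^m,$$
with $C$ independent of $W$. Expanding in $t$ verifies Chen's hypothesis for small $\delta$. ∎

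## 4. The Morse inequality

We construct envelopes by Berman's penalization method [Be].

**Proposition 4.1.** *On a compact Kähler manifold, let $\eta$ be a closed admissible form with $F(\eta)>s_0$, and let $h$ be smooth. There is $w\le h$ with $dd^cw$ bounded and $\eta_w\in K_{s_0}$, such that at almost every point*
$$F(\eta_w)=s_0,\qquad\text{or}\qquad w=h\ \text{ and }\ \eta_w=\eta_h.$$
*Moreover, $\eta_w$ is a bounded a.e. limit of smooth forms in $[\eta]$ lying in $K_{s_0}$.*

*Proof.* For large $b$ we solve
$$F(\eta_w)=s_0+\rho,\qquad\rho=e^{b(w-h)}.\tag{4.1}$$
Let $\delta=\min F(\eta)-s_0$. At a maximum of $w-h$ we have $\eta_w\le\eta_h$. Hence $s_0<F(\eta_w)\le F(C\,\mathrm{Id})$ everywhere, and $w\le h+C/b$. At a minimum of $w$ we have $\rho\ge\delta$, so $w\ge-C$.

Consider a maximum of $\log\Lambda-A_0w$. For $g=s_0+\rho$,
$$g_{1\bar1}=b\rho\,(\lambda_1-(\eta_h)_{1\bar1})+|g_1|^2/\rho.$$
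If $\lambda_1$ is large there, Lemma 2.2 and concavity give
$$\tfrac12b\rho-C\le A_0Lw\le A_0(F(\eta_w)-F(\eta))\le A_0(\rho-\delta).$$
This is impossible if $A_0\delta>C$ and $b\ge2A_0$. So $dd^cw$ is bounded independently of $b$.

These bounds depend on $h$ only through $\|h\|_{C^2}$. The function $w=0$ solves (4.1) for $h_0=-b^{-1}\log(F(\eta)-s_0)$, and $L-b\rho$ is invertible. The continuity method along the segment from $h_0$ to $h$ therefore gives a solution $w_b$.

A subsequence converges uniformly to some $w\le h$, with Hessians converging weak-$*$ in $L^\infty$. On $\{w<h\}$ we have $P_{s_0}(\eta_{w_b})\to0$ locally uniformly. Bedford–Taylor continuity gives $P_{s_0}(\eta_w)=0$ there. On $\{w=h\}$ the Hessians agree a.e., since $w\in W^{2,p}$ for all finite $p$. The last assertion follows from Mazur's lemma and the convexity of $K_{s_0}$. ∎

**Theorem 4.2.** *Let $\chi\in\alpha$ be any smooth form, and let $s\in F(\Gamma)$. Let $f$ be continuous, with $f\ge0$ in case (J) and $f\ge-\frac12$ in case (H). Suppose $P_s(\chi)\le f$ wherever $\chi\in\Gamma$. Then every subobject satisfies*
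$$P_s(\gamma)\le\int_Xf\,\omega^n.$$

*Proof.* By Lemma 3.3 there are $\epsilon_j,\delta_j\to0$ and forms $\eta_j\in\gamma+\epsilon_j[\kappa]$ that are admissible for $\omega_j=\pi^*\omega+\delta_j\kappa$. Put $\chi_j=\pi^*\chi+\epsilon_j\kappa$. Fix $j$ and compute eigenvalues with respect to $\omega_j$.

Write $\chi_j-[E]=\eta_j+dd^ch$. Then $h$ is smooth off $E$ and tends to $+\infty$ along $E$. Choose $s_0<\min F(\eta_j)$ so negative that $P_s\le\min f$ on $\{F=s_0\}$. In case (J) any $s_0<s$ has this property. In case (H) it follows from (2.1), since $\sin(\Theta-\theta)/\sin\theta\to1$ as $\Theta\to\pi$.

Apply Proposition 4.1 to a smooth obstacle that equals $h$ on $\{h\le M\}$ and is at least $M$ elsewhere. The resulting $w$ is uniformly quasi-psh and is bounded above on a fixed open set. So $\sup w$ is bounded independently of $M$, and for large $M$ the contact set lies in $\{h<M\}$.

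Thus at almost every point, either $F(\eta_j+dd^cw)=s_0$, or $\eta_j+dd^cw=\chi_j\in\Gamma$. Integrating,
$$\int_YP_s(\eta_j)\,\omega_j^n=\int_YP_s(\eta_j+dd^cw)\,\omega_j^n\le\int_Yf_j\,\omega_j^n,$$
where $f_j=\max(f,P_s(\chi_j))$ on $\{\chi_j\in\Gamma\}$ and $f_j=f$ elsewhere.

By Lemma 2.1(iv), $P_s(\chi)\le f$ wherever $\chi\in\overline\Gamma$. Hence $f_j\to f$ off the exceptional set. The forms $f_j\omega_j^n$ are dominated by a fixed volume form, and the left side tends to $P_s(\gamma)$. ∎

*Proof of Theorem B(a).* In case (J) both sides vanish for $s\ge0$, so let $s\in F(\Gamma)$. The function $f=\mathbf 1_{\{\chi\in\Gamma\}}P_s(\chi)_+$ is continuous, and Theorem 4.2 gives $V(s)\le M_\chi(s)$. Hence the convex function $V$ is finite and continuous. We claim that for $c>0$,
$$c\beta^n<V(s)\ \Longrightarrow\ \alpha\text{ contains a current in }K_{s,c}\ \Longrightarrow\ c\beta^n\le V(s).\tag{4.2}$$
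If there is no such current, Proposition 3.1 and Theorem 4.2 with $f=c$ give $V(s)\le c\beta^n$. If there is one, Proposition 3.2 and Lemma 2.1(ii) give a current in $K_{s-\delta,c}$ with analytic singularities, for every $\delta>0$. Its residual class shows that $V(s-\delta)\ge c\beta^n$. This proves (4.2).

Now let $c\beta^n>V(s)$. By (4.2) and Proposition 3.1, some smooth $\chi\in\alpha$ has $P_s(\chi)<c$ wherever $\chi\in\Gamma$. So $M_\chi(s)\le c\beta^n$. ∎

Suppose $\alpha$ contains an admissible form $\eta$. Write the last form $\chi$ as $\eta_h$ and apply Proposition 4.1 with $s_0<s$. Then $P_s(\eta_w)\le c$ a.e. The smooth approximations of $\eta_w$ show that
$$V(s)=\inf\{M_\chi(s):\chi\in\alpha\text{ admissible}\}.\tag{4.3}$$

As in [Liu], define the analytic threshold
$$s_*=\sup\{s:\alpha\text{ contains a current in }K_s\}\in[-\infty,\infty).$$
It is not $+\infty$, because in case (H) a current in $K_s$ dominates $s\omega$. When finite, it is attained by weak compactness. We have
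$$V(s)>0\iff s<s_*.\tag{4.4}$$
The forward implication follows from (4.2) and continuity. For the converse, regularize a current in $K_{s_*}$.

## 5. Proof of Theorem B(b)

When the potential varies by $\xi$, the forms $R\omega^n$ and $Q\omega^n$ vary by $dd^c\xi\wedge R'$ and $dd^c\xi\wedge Q'$, where $R',Q'$ are closed $(n-1,n-1)$-forms. For admissible forms put $\Xi=Q'-FR'$. Then $(L\xi)R\,\omega^n=dd^c\xi\wedge\Xi$, so $\Xi>0$. Define
$$\mathcal D(f,g)=\int_Xdf\wedge d^cg\wedge\Xi,\qquad\mathcal E_\Phi=\int_X\Phi(F)R\,\omega^n.$$
For smooth $\Phi$, integration by parts gives
$$d\mathcal E_\Phi(\xi)=\int dd^c\xi\wedge\big(\Phi'Q'+(\Phi-F\Phi')R'\big)=-\int\Phi''(F)\,dF\wedge d^c\xi\wedge\Xi.\tag{5.1}$$
So $\mathcal E_\Phi$ is nonincreasing along the flow when $\Phi$ is convex.

Let $\xi$ solve the linearized flow $\dot\xi=L\xi$. Then
$$\frac d{dt}\int\xi^2R\,\omega^n=2\int\xi\,dd^c\xi\wedge(Q'-FR')+\int\xi^2\,dd^cF\wedge R'.$$
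The first term equals $-2\mathcal D(\xi,\xi)+2\int\xi\,dF\wedge d^c\xi\wedge R'$. The second equals $-2\int\xi\,d\xi\wedge d^cF\wedge R'$. The mixed terms cancel, and therefore
$$2\int_0^\infty\mathcal D(\xi,\xi)\,dt\le\int\xi^2R\,\omega^n\Big|_{t=0}.\tag{5.2}$$
This applies in particular to $\xi=F$.

Let $\chi$ and $\chi_u$ be admissible. For $r\in[0,1]$, let $\varphi_t^r$ be the flow with initial potential $ru$. Then $\xi=\partial_r\varphi^r_t$ solves the linearized flow. By (5.1), Cauchy–Schwarz and (5.2),
$$\int_0^\infty|\mathcal E_\Phi(\varphi^1_t)-\mathcal E_\Phi(\varphi^0_t)|\,dt\le C\int_0^1\!\!\int_0^\infty\mathcal D(F,F)^{1/2}\mathcal D(\xi,\xi)^{1/2}\,dt\,dr<\infty.$$
For convex $\Phi$ both energies converge, so their limits agree. The limit is thus independent of the initial form, and hence equals $\inf\mathcal E_\Phi$. By uniform approximation on the range of $F$, this holds for all convex $\Phi$.

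Taking $\Phi(x)=(x-s)_+$ and using (4.3) gives $M_{\chi_t}(s)\downarrow V(s)$ for every $s$. The second distributional derivative of $M_{\chi_t}$ is the push-forward of $R(\chi_t)\omega^n$ by $F(\chi_t)$. These measures have fixed mass and uniformly bounded support, so they converge to $V''$. The formula for $\inf\mathcal E_\Phi$ follows. ∎

## 6. Proof of Theorem A

We are in case (H). A semistable $\gamma$ is a subobject of positive rank, so $\mu(\gamma)\le s_*$ by (4.4). We therefore assume $s_*>-\infty$. Fix a smooth $\chi\in\alpha$ and a potential $u_*\le0$ with $\chi_{u_*}\in K_{s_*}$.

### 6.1. A barrier, and the minimal angle

Call a quasi-psh function $v$ *strict* if $\chi_v-\epsilon\omega\in\mathcal C_{s_*}$ for some $\epsilon>0$.

**Lemma 6.1.** *There is a strict $\psi\le-1$ with analytic singularities.*

*Proof.* Let $0<\delta<1$, and suppose $\alpha$ contains no current in $\mathcal C_{s_*+\delta}$. By Proposition 3.1, some smooth form in $\alpha$ is nowhere in $\mathcal C_{s_*+\delta}$. Lemma 2.1(iv) and Theorem 4.2 with $f=-\frac12$ then give
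$$P_{s_*+\delta}(\gamma)\le-\tfrac12\beta^n\quad\text{for every subobject }\gamma.$$
By (4.4), some subobject has $P_{s_*-\delta}(\gamma)>0$. Its rank is at most $P_{s_*-2}(\gamma)\le V(s_*-2)$. So $P_{s_*+\delta}(\gamma)\ge-2\delta V(s_*-2)$, a contradiction for small $\delta$.

Thus $\alpha$ contains a current in some $\mathcal C_{s_*+\delta}$. Its potential is strict because $\operatorname{arccot}$ is Lipschitz. Now apply Proposition 3.2. ∎

Let $Z=\{\psi=-\infty\}$. For $0<\tau<1$ the function $v_\tau=(1-\tau)u_*+\tau\psi$ is strict. Since $\chi_\psi+M\omega\in K_{s_*}$ for large $M$,
$$\chi_{v_\tau}+\tau M\omega\in K_{s_*}.\tag{6.1}$$

**Lemma 6.2.** *Every $s<s_*$ close to $s_*$ is the slope of a semistable class. Hence $s_*=\cot\theta_{\min}$.*

*Proof.* Put $K'=\mathcal C_{s_*}\cap K_{s_*-1}$. By (6.1), Lemma 2.1(ii) and Proposition 3.2, there is $v$ with analytic singularities such that $\chi_v-\epsilon\omega\in K'$ for some $\epsilon>0$. Its residual class $\gamma$ has $P_{s_*}(\gamma)\le V(s_*)=0$.

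At a point where $v$ is smooth, add a cut-off pole $t\log|z|^2$ with $t>0$ small, and blow up the point. The new residual class $\gamma_1$ contains a smooth form lying in $K'$ on a dense open set, and
$$P_{s_*}(\gamma_1)=P_{s_*}(\gamma)-t^n<0.$$
So $P_s(\gamma_1)<0$ for $s<s_*$ close to $s_*$.

Regularizing $u_*$ gives a class $\gamma_0$ with a smooth form in $K_s$, so $P_s(\gamma_0)\ge0$. On a common modification, some convex combination of $\gamma_0$ and $\gamma_1$ has $P_s=0$. It contains a smooth form lying in $\mathcal C_s\cap K_{s_*-1}$ on a dense open set. By Lemma 3.3(i) it is semistable of slope $s$. ∎

This proves the first assertions of Theorem A.

### 6.2. Uniform estimates

Let $(G,g_*)$ be either $(\widehat F_{s_*},0)$ or, if $\chi$ is admissible, $(F,s_*)$. In both cases $\{G\ge g_*\}=K_{s_*}$. Let $\varphi_t$ be the flow of Lemma 2.3, and put
$$a(t)=\sup_X\varphi_t,\qquad\bar\chi_t=\frac1t\int_0^t\chi_{\varphi_\tau}\,d\tau.$$
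The functions $\varphi_t-a(t)$ are uniformly quasi-psh, hence precompact in $L^1$. Property (V) and the maximum principle give the comparison
$$v\le\varphi_{t_0},\quad\chi_v\in\{G\ge\sigma\}\quad\Longrightarrow\quad v+\sigma t\le\varphi_{t_0+t}\ \ (t\ge0).\tag{6.2}$$

**Lemma 6.3.** *The function $a$ is subadditive, $a(t)/t\to g_*$, and every weak limit of $\bar\chi_t$ lies in $K_{s_*}$.*

*Proof.* Subadditivity follows from the comparison principle, so $a(t)/t$ has a limit $\sigma$. Applying (6.2) to $u_*$ gives $\sigma\ge g_*$.

By concavity $G(\bar\chi_t)\ge\varphi_t/t$, and $\varphi_t/t\to\sigma$ in $L^1$. So for $\sigma'<\sigma$, the form $\bar\chi_t$ lies in $\{G\ge\sigma'\}$ outside a set of measure tending to zero. Since $\bar\chi_t$ is uniformly bounded below, (3.1) shows that every weak limit lies in $\{G\ge\sigma\}$. By the definition of $s_*$ and Lemma 2.1(iii), $\sigma\le g_*$. ∎

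The next lemma is a form of the subsolution inequality of [Sz].

**Lemma 6.4.** *Given $\epsilon>0$ there are $\delta,N_1>0$ such that, if $G(A)$ lies in the fixed interval, $\lambda_1(A)\ge N_1$ and $B-\epsilon\in\mathcal C_{s_*}$, then*
$$G(A)+DG_A(B-A)\ge g_*+2\delta.$$

*Proof.* Take $A$ diagonal. Averaging over diagonal unitaries, we may take $B$ diagonal too. By Lemma 2.1(iii), $\sum_{j\ge2}\operatorname{arccot}B_{jj}\le\theta_{\min}-\epsilon'$. Also $B_{11}\ge s_*$. So there are $M,\delta>0$ independent of $B$ such that $B'=B+\operatorname{diag}(M,0,\dots,0)$ has $G(B')\ge g_*+3\delta$. By concavity the left side is at least $G(B')-MG_1(A)$, and $G_1\le C\Lambda^{-2}$. ∎

**Proposition 6.5.** *If $v$ is strict with analytic singularities, there are $A_0,C$ such that for all $t$,*
$$1\le\Lambda\le Ce^{A_0(\varphi_t-a(t)-v)}.$$
*For every strict $v$ there is $C_v$ with $\varphi_t-a(t)\ge v-C_v$ for all $t$.*

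*Proof.* The second claim follows from the first and Proposition 3.2. For the first, assume $v\le0$ and take $\delta$ from Lemma 6.4. Set
$$c(t)=\min_{0\le\tau\le t}\big(a(\tau)+(g_*+\delta)(t-\tau)\big).$$
By Lemma 6.3, $a-C\le c\le a$. Moreover $c(t)-(g_*+\delta)t$ is nonincreasing. Put $w=v+c-\varphi$, and let $m$ be its maximum on $X\times[0,t_1]$.

Fix $A_0>C_0/\delta$. Let $U+A_0w$ attain its maximum on $X\times[0,t_1]$ at $(x_0,t_0)$. Then $v$ is smooth near $x_0$. Replace $c$ by $c(t_0)+(g_*+\delta)(t-t_0)$. This does not increase $w$ for $t\le t_0$, so the point remains a maximum over earlier times.

If $t_0>0$ and $\lambda_1$ is large there, Lemma 6.4 gives $(\partial_t-L)w\le-\delta$ for the modified $w$. This contradicts Lemma 2.3. Hence $U(x_0,t_0)\le C$, and
$$\Lambda\le Ce^{A_0(m-w)}\quad\text{on }X\times[0,t_1].\tag{6.3}$$

It remains to bound $m$, which we do using (6.3), in the spirit of [SW]. At a time when $\max_Xw=m$, put $f=e^{A_0(w-m)}$. Then $f$ is continuous, $0\le f\le1$ and $\max f=1$. Off the poles of $v$,
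$$\Delta f\ge A_0f\,\Delta w\ge-Cf\Lambda\ge-C.$$
This inequality extends across the poles. The mean value inequality gives $\int f\omega^n\ge C^{-1}$. So $f\ge C^{-1}$ on a set of measure at least $C^{-1}$, after enlarging $C$. On that set,
$$m\le w+C\le a-\varphi+C.$$
The $L^1$ bound for $a-\varphi$ gives $m\le C$, independently of $t_1$. ∎

Taking $v=\psi$, we see that $\varphi_t-a(t)$ is bounded in $C^k_{loc}(X\setminus Z)$ for every $k$.

### 6.3. Existence and regularity

Use the flow of $\widehat F_{s_*}$, which needs no admissible initial form. A subsequence of $\frac1t\int_0^t(\varphi_\tau-a(\tau))\,d\tau$ converges in $L^1(X)$ and in $C^\infty_{loc}(X\setminus Z)$ to a function $u$. By Lemma 6.3, $T=\chi_u\in K_{s_*}$. By Proposition 6.5,
$$u\ge v-C_v\quad\text{on }X\setminus Z,\text{ for every strict }v.\tag{6.4}$$

Suppose $F(T)>s_*$ somewhere on $X\setminus Z$. Then $T-f\omega\in K_{s_*}$ for some continuous $f\ge0$, $f\not\equiv0$. Apply Proposition 3.2 and Lemma 2.1(ii),(iii). For every $\delta>0$ we get a current with analytic singularities that lies in $K_{s_*-\delta}$ and satisfies $F\ge s_*+c$ a.e. on $\{f>\frac12\max f\}$. Here $c>0$ is independent of $\delta$.

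Since $R$ is bounded below on $K_{s_*}$, we obtain $V(s_*-\delta)\ge c'>0$ for all $\delta>0$. This contradicts continuity and $V(s_*)=0$. So $\Theta(T)=\theta_{\min}$ on $X\setminus Z$. Non-pluripolar products do not charge $Z$, so (1.2) holds.

### 6.4. Uniqueness

Let $\chi_v\in K_{s_*}$, and let $L$ be the linearization of $F$ at $T$ on $X\setminus Z$. By (V) and concavity, $L(v-u)\ge0$ in the viscosity sense. By the strong maximum principle, it suffices to show that $v-u$ attains its maximum on the connected set $X\setminus Z$. We may assume $Z\ne\emptyset$.

Put $\rho=-\log(-\psi)$. It tends to $-\infty$ at $Z$, and
$$dd^c\rho=\frac{dd^c\psi}{-\psi}+\frac{d\psi\wedge d^c\psi}{\psi^2}\ge-C\omega.$$
On a log resolution, $\psi$ is locally $\sum a_j\log|y_j|^2$ plus a smooth function, with $a_j>0$. So $|d\psi|_\omega\ge c/\min|y_j|-C$, while $\psi$ grows only logarithmically. Hence $\Delta\rho\to+\infty$ at $Z$.

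For small $\epsilon>0$ the function $b=\psi+\epsilon\rho$ is strict. Where $\lambda_1(T)\ge N_1$, Lemma 6.4 gives $L(b-u)>0$. Where $\lambda_1(T)\le N_1$, the operator $L$ is uniformly elliptic, while $\chi_b$ is bounded below and its trace tends to infinity at $Z$. Therefore $L(b-u)>0$ on $O\setminus Z$, for some small open neighbourhood $O$ of $Z$.

For $0<\tau<1$, apply (6.4) to the strict function $(1-\tau)v+\tau\psi$. It gives
$$\zeta_\tau:=(1-\tau)(v-u)+\tau(b-u)\le C_\tau+\tau\epsilon\rho.$$
So $\zeta_\tau$ attains its maximum on $X\setminus Z$. It cannot do so in $O\setminus Z$, where it is a strict viscosity subsolution. Thus $\zeta_\tau\le\max_{X\setminus O}\zeta_\tau$. Letting $\tau\to0$ gives $v-u\le\max_{X\setminus O}(v-u)$. Hence $v-u$ is constant, which proves (a).

To finish (b), we use an observation from [Liu, §2]: a Kähler current $S$ satisfies $\langle S^n\rangle_{ac}=(S_{ac})^n$. The inequality $\ge$ follows by truncation, mollification and Fatou's lemma. For the converse, suppose $\langle S^n\rangle\ge f\,(dd^c|z|^2)^n$ in a chart. The mixed Monge–Ampère inequality [BEGZ, Proposition 1.11] gives
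$$\tfrac1n(\det B)^{1/n}\operatorname{tr}(B^{-1}S_{ac})\ge f^{1/n}\quad\text{a.e.}$$
for every constant $B>0$. Minimizing over a countable dense set of $B$ gives $\det S_{ac}\ge f$.

If $T'$ solves (1.2), apply this identity to $T'+t\omega$ for large $t$ and compare coefficients. We get $P_{s_*}(T'_{ac})=0$ a.e. If $\Theta(T'_{ac})\le\pi$, then (2.1) forces $\Theta(T'_{ac})=\theta_{\min}$. So $T'=T$ by (a).

### 6.5. Convergence of the dHYM flow

Now take $G=F$, and let $t_k\to\infty$. Along a subsequence, $\varphi_{t_k+t}-a(t_k)$ converges smoothly on compact subsets of $(X\setminus Z)\times\mathbb R$ to a solution $\varphi^\infty_t$ of the flow. At $t=0$ we may also assume convergence in $L^1(X)$.

By (5.2) with $\xi=F$, the function $\dot\varphi^\infty$ is constant in space. Since $\ddot\varphi^\infty=L\dot\varphi^\infty=0$, it equals a constant $\sigma$. So $\chi_{\varphi_0^\infty}\in K_\sigma$.

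Given $\delta>0$, (6.1) and Lemma 2.1(ii) provide a strict $v_\tau$ with $\chi_{v_\tau}\in K_{s_*-\delta}$. Proposition 6.5 and (6.2) give
$$\varphi^\infty_0+\sigma t\ge v_\tau-C+(s_*-\delta)t\qquad(t\ge0).$$
Thus $\sigma\ge s_*$, and $\chi_{\varphi_0^\infty}=T$ by (a). The sequence $t_k$ was arbitrary, so (c) follows. ∎

## 7. Proof of Theorem C

Let $\alpha=c_1(\mathcal L)$, and fix a metric on $\mathcal L$ with Kähler curvature form $\chi$. A test configuration $\mathcal X$ is given by a basis $(S_a)$ of $H^0(X,\mathcal L^k)$, with $\mathcal L^k$ very ample, and by weights $w_a$. Rational weights are allowed, since the quotient in Theorem C is scale invariant. Put
$$\phi_t=\frac1k\log\sum_ae^{kw_at}|S_a|^2,\qquad\chi_t=\chi_{\phi_t}.$$
By [LS, §2], with volumes normalized as $\chi^n$,
$$-\mathcal F(\mathcal X)=\lim_{t\to\infty}\int\dot\phi_t\,(F(\chi_t)-\mu)\,\chi_t^n,\qquad\|\mathcal X\|^2=\lim_{t\to\infty}\min_{r\in\mathbb R}\int(\dot\phi_t-r)^2\chi_t^n.$$

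Let $e=\int(s-\mu)^2d\nu$. By Theorem B the infimum in Theorem C is $\sqrt e$. By [LS, Theorem 2] the supremum is at most $\sqrt e$. We may therefore assume $e>0$. It suffices to construct, for each small $\epsilon>0$, a test configuration with
$$-2\mathcal F(\mathcal X)-\|\mathcal X\|^2\ge e-C\epsilon.\tag{7.1}$$
Indeed, (7.1) gives $\mathcal F<0$. The norm is then nonzero, since a test configuration of norm zero has trivial normalization [BHJ]. Finally $\mathcal F^2/\|\mathcal X\|^2\ge-2\mathcal F-\|\mathcal X\|^2$.

**Step 1: the construction.** Fix a rational $s_0<\min F(\chi)$ and put $u_0=0$. Choose rationals $s_0<s_1<\dots<s_N<s_*$ with all gaps, including $s_*-s_N$, at most $\epsilon$.

For $i\ge1$, choose $c>0$ with $V(s_i)-\epsilon<c\beta^n<V(s_i)$. By continuity, (4.2) and Proposition 3.2, there is a current with analytic singularities in $K_{s',c}$ for some $s'>s_i$. Multiply its potential by a rational number slightly less than $1$, and call the result $u_i$. By concavity of $F-c/R$, we have $\chi_{u_i}\in K_{s_i,c}$. So the residual class $\gamma_i$ satisfies
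$$P_{s_i}(\gamma_i)\ge V(s_i)-\epsilon.$$

On the blow-up of the singularity ideal, $\gamma_i$ is a proper convex combination of a nef class and an ample class. Hence it is semiample on the resolution. So for a sufficiently divisible $k$ there are subspaces $H_i\subset H_0=H^0(X,\mathcal L^k)$ with $u_i=\frac1k\log\sum|S|^2+O(1)$, where $S$ runs over a basis of $H_i$.

Choose a basis $(S_a)$ adapted to the filtration $\mathcal W_i=H_i+\dots+H_N$, and set $w_a=\max\{s_i:S_a\in\mathcal W_i\}$. This defines $\mathcal X$. Uniformly for $t\ge0$,
$$\phi_t=\max_i(u_i+s_it)+O(1).\tag{7.2}$$

**Step 2: interpolating subobjects.** Let $s\in(s_0,s_N)$ be rational. Let $\Delta_s$ be the polytope of probability vectors $p$ with $\sum p_is_i\ge s$. For a sufficiently divisible integer $l$, put
$$u^s=\frac1l\log\sum_{p\text{ vertex of }\Delta_s}e^{l\sum p_iu_i}.$$
The form $\chi_{u^s}$ dominates a combination of the $\chi_{u_i}$ with weights in $\Delta_s$. So $\chi_{u^s}\in K_s$ by concavity. On a common resolution, $\chi_{u^s}$ is the sum of a divisor and a smooth form; let $\gamma^s$ be the class of that form.

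Suppose $s_{i-1}<s\le s_i$. Then $u^s\ge u_i$, so $\gamma^s-\gamma_i$ is the class of an effective divisor $D$. Let $\eta_\tau$ be the segment joining the two residual forms. It lies in $K_s$ on a dense open set, where $Q'-sR'=\Xi+(F-s)R'\ge0$. By continuity this form is semipositive everywhere, and
$$P_s(\gamma^s)-P_s(\gamma_i)=\int_0^1\!\int_D(Q'-sR')(\eta_\tau)\,d\tau\ge0.$$
Since $V$ is Lipschitz by Theorem B, we obtain
$$P_s(\gamma^s)\ge P_{s_i}(\gamma_i)\ge V(s)-C\epsilon.\tag{7.3}$$

**Step 3: the Legendre transform.** Following the method of [RWN], we show that for $0\le j\le n$,
$$\lim_{t\to\infty}\int_{\{\dot\phi_t>s\}}\chi_t^j\wedge\omega^{n-j}=(\gamma^s)^j\cdot\beta^{n-j}.\tag{7.4}$$
For $t\ge0$ put $v_t=\inf_{t'\ge t}(\phi_{t'}-st')$. By Kiselman's minimum principle it is $\chi$-psh. By (7.2) and linear programming duality, $v_0=u^s+O(1)$. Also $0\le v_t-v_0\le Ct$.

Let $X^\circ$ be the set where no $S_a$ vanishes. The function $v_t-u^s$ is bounded, so Bedford–Taylor theory on the resolution gives
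$$\int_{X^\circ}\chi_{v_t}^j\wedge\omega^{n-j}=(\gamma^s)^j\cdot\beta^{n-j}.$$
On $X^\circ$ we have $\dot\phi_t\uparrow s_N>s$ locally uniformly. Hence $v_t$ is locally the infimum of a compact family of smooth functions. Being both semiconcave and quasi-psh, it lies in $W^{2,p}_{loc}(X^\circ)$ for all finite $p$.

By convexity in $t$, $v_t=\phi_t-st$ on $\{\dot\phi_t>s\}$, and $v_t=v_0$ elsewhere. Therefore
$$(\gamma^s)^j\cdot\beta^{n-j}=\int_{\{\dot\phi_t>s\}}\chi_t^j\wedge\omega^{n-j}+\int_{X^\circ\cap\{\dot\phi_t\le s\}}\chi_{v_0}^j\wedge\omega^{n-j}.$$
The last domain decreases to the empty set, which proves (7.4).

**Step 4: conclusion.** Put $m_t(s)=\int_{\{\dot\phi_t>s\}}(F(\chi_t)-s)\,\chi_t^n$. The integrals in (7.4) are monotone in $s$ and uniformly bounded. So they converge for all but countably many real $s$, and (7.3) gives
$$\lim_{t\to\infty}m_t(s)\ge V(s)-C\epsilon\quad\text{for a.e. }s\in(s_0,s_N).$$
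For $s\ge s_N$ we have $m_t(s)=0$ and $V(s)\le C\epsilon$. For $s\ge s_*$ we have $V(s)=0$.

For $x\ge s_0$ and any $y$,
$$2(x-\mu)(y-\mu)-(x-\mu)^2=2(s_0-\mu)(y-\mu)-(s_0-\mu)^2+2\int_{s_0}^x(y-s)\,ds.$$
Take $(x,y)=(\dot\phi_t,F(\chi_t))$, integrate against $\chi_t^n$, and let $t\to\infty$. Since $\int(F-\mu)\chi_t^n=0$,
$$-2\mathcal F(\mathcal X)-\|\mathcal X\|^2\ge-(s_0-\mu)^2\alpha^n+2\int_{s_0}^\infty V(s)\,ds-C\epsilon.$$
Now take $x=y$ in the same identity and integrate against $\nu$. By Theorem B, $\nu$ is supported in $[s_0,\infty)$, has mass $\alpha^n$ and barycentre $\mu$, and satisfies $V(s)=\int(x-s)_+\,d\nu(x)$. Hence
$$e=-(s_0-\mu)^2\alpha^n+2\int_{s_0}^\infty V(s)\,ds.$$
This proves (7.1), and with it Theorem C. ∎

## References

[AB] M. Atiyah, R. Bott, *The Yang–Mills equations over Riemann surfaces*, Philos. Trans. Roy. Soc. London A 308 (1983).

[BCD] S. Brendle, K. Choi, P. Daskalopoulos, *Asymptotic behavior of flows by powers of the Gaussian curvature*, Acta Math. 219 (2017).

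[Be] R. Berman, *From Monge–Ampère equations to envelopes and geodesic rays in the zero temperature limit*, Math. Z. 291 (2019).

[BEGZ] S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Monge–Ampère equations in big cohomology classes*, Acta Math. 205 (2010).

[BHJ] S. Boucksom, T. Hisamoto, M. Jonsson, *Uniform K-stability, Duistermaat–Heckman measures and singularities of pairs*, Ann. Inst. Fourier 67 (2017).

[Ch] G. Chen, *The J-equation and the supercritical deformed Hermitian–Yang–Mills equation*, Invent. Math. 225 (2021).

[Chu] J. Chu, *$C^{2,\alpha}$ regularities and estimates for nonlinear elliptic and parabolic equations in geometry*, Calc. Var. PDE 55 (2016).

[CJY] T. Collins, A. Jacob, S.-T. Yau, *(1,1) forms with specified Lagrangian phase: a priori estimates and algebraic obstructions*, Camb. J. Math. 8 (2020).

[CLT] J. Chu, M.-C. Lee, R. Takahashi, *A Nakai–Moishezon type criterion for supercritical deformed Hermitian–Yang–Mills equation*, J. Differential Geom. 126 (2024).

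[D1] J.-P. Demailly, *Regularization of closed positive currents and intersection theory*, J. Algebraic Geom. 1 (1992).

[DMS] V. Datar, R. Mete, J. Song, *Minimal slopes and bubbling for complex Hessian equations*, arXiv:2312.03370.

[DP] V. Datar, V. Pingali, *A numerical criterion for generalised Monge–Ampère equations on projective manifolds*, Geom. Funct. Anal. 31 (2021).

[FLZZ] J. Fu, X. Li, D. Zhang, Z. Zhang, *On semistable Hessian type equations*, arXiv:2611.41861.

[FM] H. Fang, B. Ma, *The J-null locus and local regularity of weak solutions of the semistable J-equation*, arXiv:2609.26340.

[Fu] X. Fu, *On the Datar–Mete–Song minimal slope conjecture*, arXiv:2608.01198.

[FYZ] J. Fu, S.-T. Yau, D. Zhang, *A new flow solving the LYZ equation in Kähler geometry*, J. Differential Geom. 128 (2024).

[La] A. Lamari, *Courants kählériens et surfaces compactes*, Ann. Inst. Fourier 49 (1999).

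[Liu] J. Liu, *The J-equation at the birational minimal slope*, arXiv:2609.28411.

[LS] M. Lejmi, G. Székelyhidi, *The J-flow and stability*, Adv. Math. 274 (2015).

[Mu] R. Murakami, *Weak solutions of the generalized Monge–Ampère equation and the supercritical deformed Hermitian–Yang–Mills equation: boundary cases*, arXiv:2605.29258.

[RWN] J. Ross, D. Witt Nyström, *Analytic test configurations and geodesic rays*, J. Symplectic Geom. 12 (2014).

[So] J. Song, *Nakai–Moishezon criterions for complex Hessian equations*, arXiv:2012.07956.

[SW] J. Song, B. Weinkove, *On the convergence and singularities of the J-flow with applications to the Mabuchi energy*, Comm. Pure Appl. Math. 61 (2008).

[Sz] G. Székelyhidi, *Fully non-linear elliptic equations on compact Hermitian manifolds*, J. Differential Geom. 109 (2018).

[TWWY] V. Tosatti, Y. Wang, B. Weinkove, X. Yang, *$C^{2,\alpha}$ estimates for nonlinear elliptic equations in complex and almost complex geometry*, Calc. Var. PDE 54 (2015).
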